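\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{The Euler limit of an interacting Newtonian gas\\ with weak Enskog collisions and unbounded velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

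\begin{document}
\maketitle

\begin{quote}\textbf{Abstract:}
We derive the compressible Euler equations, including the energy equation and a non-ideal pressure law, from Newtonian particles at a fixed small density perturbed by weak noise. The kinetic energy is $|v|^2/2$. Olla, Varadhan and Yau obtained such a limit in 1993 after replacing this energy by one with bounded velocities, because relative entropy does not control the cubic energy current. Here large velocities are neither truncated nor damped, and no assumption is made on their evolution. The interaction belongs to a class of finite-range many-body potentials with bounded forces. The noise consists of rare binary collisions of Enskog type and of Brownian kicks whose total effect tends to zero. The proof uses a many-particle relative entropy weighted by the local temperature, in whose balance the cubic current of the fast particles cancels.
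\end{quote}

\section{Introduction}

\subsection{The Enskog particle system}
In the mollified Enskog model, which goes back to Povzner \cite{P62}, two nearby particles with velocities $v_k,v_j$ collide at a random time and leave with velocities
\begin{equation}\label{COLL}
 v_k^\star=v_k+(v_j-v_k,\bn)\bn,\qquad v_j^\star=v_j-(v_j-v_k,\bn)\bn,\qquad \bn\in S^2 .
\end{equation}
Friesen, R\"udiger and Sundar \cite{FRS19} constructed the corresponding particle system for hard and soft potentials. They identified its mean-field limit points with the Enskog processes of \cite{ARS17}.

The model is motivated by moderately dense gases. Its equilibrium states, however, are those of a perfect gas, whereas the pressure of a dense gas depends on the forces between its molecules. In this work we keep these forces and use the collisions \eqref{COLL} only as a weak perturbation of Newton's equations. Our aim is to derive
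\begin{equation}\label{EULER}
 \partial_t\rho+\Div(\rho u)=0,\qquad
 \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P=0,\qquad
 \partial_t e+\Div((e+P)u)=0,
\end{equation}
where the pressure $P$ and the energy density $e$ are given by equilibrium statistical mechanics.

\subsection{Known derivations of the Euler equations}
The problem was formulated by Morrey \cite{M55}. A recent account is given by Pulvirenti and Simonella \cite{PS26}. The available results fall into three groups.

\textbf{Case of a kinetic regime.} Lachowicz and Pulvirenti \cite{LP90} obtained \eqref{EULER} from a stochastic system of Povzner type, and Deng, Hani and Ma \cite{DHM25} obtained it from hard spheres at vanishing density. Both pass through a kinetic equation, and the resulting pressure is that of a perfect gas.

\textbf{Case of fixed density and bounded velocities.} Olla, Varadhan and Yau \cite{OVY93} treated Hamiltonian dynamics with a weak noise that exchanges momenta between nearby particles, using the relative entropy method of Yau \cite{Y91}. They obtained the thermodynamic pressure, but had to replace $|v|^2/2$ by a kinetic energy with bounded gradient. This also changes the limiting equations.

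\textbf{Case of fixed density and assumed tail bounds.} Nachtergaele and Yau \cite{NY03} kept the quadratic kinetic energy in their work on fermions. Among other hypotheses they assume a Gaussian bound on the momenta at all times, and they note that no proof of such a bound is known even for classical particles.

\subsection{The role of large velocities}
The time derivative of the entropy relative to a local Gibbs state with temperature $\vt$ contains the term $\sum_k|v_k|^2\,v_k\cdot\nabla(1/\vt)$. Relative entropy controls only quantities with finite exponential moments, and a cubic polynomial has none under a Maxwellian.

For fluid equations there is a way around the energy current. One multiplies the local entropy inequality by the temperature and combines it with conservation of the \emph{total} energy. This is the relative energy method of Feireisl and Novotn\'y \cite{FN12}, which B\v{r}ezina and Feireisl \cite{BF18} applied to \eqref{EULER}. We borrow this idea. To use it for particles one must localize the entropy of a correlated $N$-particle law and estimate its flux. That flux is carried by the particles, by the collisions and by the forces. The two contributions of this work are
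\begin{enumerate}
 \item[(i)] a balance inequality for a temperature-weighted $N$-particle relative entropy, in which the current of the fast particles does not appear;
 \item[(ii)] a derivation of \eqref{EULER} for an interacting gas at fixed density with kinetic energy $|v|^2/2$.
\end{enumerate}
To our knowledge, (ii) is the first such derivation that requires no unproved assumption on the dynamics. Its limitations are listed in Remark \ref{SCOPE}.

\section{Preliminaries}

\subsection{Assumptions}
We measure lengths in microscopic units and time in macroscopic units. There are $N$ particles $z_k=(r_k,v_k)\in\T_\e\times\R^3$, where $\T_\e$ is the three-dimensional torus of side $\e^{-1}$ and $N$ is of order $\e^{-3}$. The potential energy and the forces are
\[
 U=\int\Phi(\psi(x))\,dx,\qquad \psi(x)=\sum_k\chi(x-r_k),\qquad
 f_k=-\nabla_{r_k}U=\int\Phi'(\psi(x))\nabla\chi(x-r_k)\,dx .
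\]
\begin{enumerate}
 \item[(A1)] The function $\chi\ge0$ is smooth and supported in $\{|x|\le\frac12\}$. The function $\Phi$ is smooth on $[0,\infty)$, with $\Phi(0)=0$ and $|\Phi''(s)|\le C(1+s)^{-2}$.
\end{enumerate}
Thus $\Phi'$ and the forces are bounded, and the interaction has range one.

\begin{Example}
The choice $\Phi(s)=1-e^{-s}$ is a smooth version of the Widom--Rowlinson fluid \cite{WR70}. If $\chi$ is even and $\Phi(s)=s^2/2$ on $[0,s_0]$, then the forces are those of the pair potential $\chi*\chi$ wherever $\psi\le s_0$. The level $s_0$ is arbitrary but fixed.
\end{Example}

The particle system is the Markov process with generator
\begin{equation}\label{GEN}
 L=\e^{-1}\cA+\cC+\nu\sum_k\Delta_{v_k},\qquad
 \cA=\sum_k\big(v_k\cdot\nabla_{r_k}+f_k\cdot\nabla_{v_k}\big),\qquad
 \cC Y=\sum_{k<j}c_{kj}\int_{S^2}(Y^\star-Y)\,d\bn .
\end{equation}
Here $d\bn$ is the uniform probability and $Y^\star$ is the value of $Y$ after the collision \eqref{COLL}.
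\begin{enumerate}
 \item[(A2)] The function $\beta$ is smooth and even, with $\1_{\{|x|\le1/2\}}\le\beta\le\1_{\{|x|\le1\}}$. With $\beta_{kj}=\beta((r_k-r_j)/R)$,
 \[
  c_{kj}=\frac{\lambda\,\beta_{kj}}{\sum_l\beta_{kl}+\sum_l\beta_{jl}},\qquad \lambda=\e^{-a},\quad R=\e^{-b},\qquad 0<10b\le a<1-b .
 \]
 \item[(A3)] The intensity $\nu=\nu_\e\in(0,1]$ satisfies $\nu|\log\e|\to\infty$ as $\e\to0$.
\end{enumerate}
Note that $\sum_jc_{kj}\le\lambda$. In unit time a particle has about $\e^{-1}$ Newtonian encounters and about $\e^{-a}$ random collisions, and $a$ may be arbitrarily small.

\subsection{Equilibrium states}
Fix $\vt_*>0$. Densities of laws of unordered configurations $\omega$ are taken with respect to the measure $\sum_n dz_1\cdots dz_n/n!$, or its analogue for positions. Given a bounded region $O$, a configuration outside $O$, an activity $\zeta(x)>0$ and a temperature $\vt(x)\ge\vt_*/2$, the Gibbs measure for the positions in $O$ has density proportional to
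\[
 \prod_k\zeta(r_k)\,\exp\Big(-\int\frac{\Phi(\psi(x))}{\vt(x)}\,dx\Big).
\]
Inserting a particle at $x$ multiplies this density by a factor $\gamma(x,\omega)$. It depends only on the particles within distance one of $x$, and
\begin{equation}\label{PAP}
 c\,\zeta(x)\le\gamma(x,\omega)\le C\zeta(x).
\end{equation}
Write $D_xY(\omega)=Y(\omega\cup\{x\})-Y(\omega)$. Throughout, $W_k$ denotes one of the bounded local observables
\[
 1,\qquad U_k=\int\chi(x-r_k)\frac{\Phi(\psi(x))}{\psi(x)}\,dx,\qquad
 \Xi_k^{ij}=-\int\Phi'(\psi(x))\,(x-r_k)_i\,\partial_j\chi(x-r_k)\,dx .
\]
We have $U=\sum_kU_k$. For a smooth function $\eta$, an integration by parts gives
\begin{equation}\label{STRESS}
 \sum_k\eta(r_k)f_k=\sum_k\int(\eta(r_k)-\eta(x))\Phi'(\psi)\nabla\chi(x-r_k)\,dx-\int\Phi(\psi)\nabla\eta\,dx .
\end{equation}
The following low-density facts are standard. A proof is included in the Appendix.

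\begin{Lemma}\label{GIBBS}
There is $\zeta_*>0$ such that the following holds for $\zeta\le\zeta_*$, uniformly in $O$ and in the outside configuration.
\begin{enumerate}
 \item[(a)] The Gibbs measure is dominated by a Poisson process of bounded intensity.
 \item[(b)] If $|D_xY|\le g(x)\le1$, then $\log\E\, e^{Y-\E Y}\le C\int g^2$.
 \item[(c)] There are smooth functions $\la W\ra(\zeta,\vt)$ with the following property. If $\zeta$ and $1/\vt$ are $\delta$-Lipschitz (with $\delta\ge\e$ when $O\subset\T_\e$), then
 \[
  \E\sum_{r_k\in dx}W_k=\Big(\la W\ra(\zeta(x),\vt(x))+O\big(\delta+2^{-\mathrm{dist}(x,O^c)}\big)\Big)dx .
 \]
 \item[(d)] For constant parameters, the logarithm of the partition function per unit volume of a large cube converges to a function $\fp(\zeta,\vt)$. It satisfies $\zeta\partial_\zeta\fp=\la1\ra$ and $\vt^2\partial_\vt\fp=\la U\ra$. Moreover $c\zeta\le\la1\ra\le C\zeta$ and $\partial_\zeta\la1\ra>0$.
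 \item[(e)] The virial identity $\la\Xi^{ij}\ra=\big(\la U\ra+\vt\fp-\vt\la1\ra\big)\delta_{ij}$ holds.
\end{enumerate}
\end{Lemma}

By (d) there is $\rho_1>0$ such that the density $\rho=\la1\ra\in(0,\rho_1)$ can be used as a parameter in place of $\zeta$. The equation of state in \eqref{EULER} is
\begin{equation}\label{EOS}
 P=\vt\,\fp(\rho,\vt),\qquad e=\tfrac12\rho|u|^2+\tfrac32\rho\vt+\la U\ra(\rho,\vt).
\end{equation}

\subsection{Local Gibbs states}
The Brownian kicks supply energy at rate $3\nu$ per particle. We therefore first consider
\begin{equation}\label{HEAT}
 \partial_t\rho+\Div(\rho u)=0,\qquad
 \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P=0,\qquad
 \partial_t e+\Div((e+P)u)=3\nu\rho
\end{equation}
on the unit torus $\T^3$. When a function on $[0,T]\times\T^3$, or one of its derivatives, is used on $\T_\e$, it is evaluated at $(t,\e r)$.

Let $(\rho,u,\vt)$ be a solution. The \emph{local Gibbs state} $G_t$ is defined as follows. The positions have the Gibbs law on $\T_\e$ with temperature $\vt$ and activity $\zeta(\rho,\vt)$. Given the positions, the velocities are independent with densities
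\[
 M(z_k)=(2\pi\vt)^{-3/2}\exp\big(-|v_k-u|^2/(2\vt)\big).
\]
Fix an integer $N$ such that the $G_0$-probability of having $N$ particles is at least $\e^4$. Such values satisfy $N\le C\e^{-3}$, and all other values together have probability $O(\e)$. We start the process from $G_0$ conditioned on having $N$ particles, labelled at random. Its density at time $t$ is denoted by $F_t$. The symbol $H(F_t|G_t)$ stands for the relative entropy of the laws of the unordered configurations.

\section{Discussion of the main result}

\subsection{The result}
The first theorem shows that the law of the whole system stays close to local equilibrium.

\begin{Theorem}\label{MAIN}
Assume (A1)--(A3). There are $\rho_*=\rho_*(\chi,\Phi,\vt_*)>0$ and $\delta=\delta(a,b)>0$ with the following property. Let $(\rho,u,\vt)$ be solutions of \eqref{HEAT}, \eqref{EOS} on $[0,T]\times\T^3$ which, uniformly in $\e$, are bounded in $C^2$ and satisfy
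\[
 \vt\ge\vt_*,\qquad 0<c\le\rho\le\rho_* .
\]
Then, for all sufficiently small $\e$,
\[
 \sup_{t\in[0,T]}\e^3H(F_t|G_t)\le\e^{\delta}.
\]
\end{Theorem}

Letting the kicks vanish, we obtain the Euler limit.

\begin{Theorem}\label{LIMIT}
Assume (A1)--(A3) and $\nu\to0$. Let $(\rho,u,\vt)$ be a smooth solution of \eqref{EULER}, \eqref{EOS} on $[0,T]\times\T^3$ with $\vt>\vt_*$ and $0<\rho<\rho_*$. Start the particle system as above from its initial values. Then, for every $J\in C^1(\T^3)$ and small $\e$,
\[
 \sup_{t\in[0,T]}\E\left|\e^3\sum_{k=1}^NJ(\e r_k(t))
 \begin{pmatrix}1\\ v_k(t)\\ \frac12|v_k(t)|^2+U_k(t)\end{pmatrix}
 -\int_{\T^3}J\begin{pmatrix}\rho\\ \rho u\\ e\end{pmatrix}(t,x)\,dx\right|\le C\nu .
\]
\end{Theorem}

The threshold $\rho_*$ does not depend on $\e$. The flow need not be close to a constant state, and $T$ is any time before the first singularity for which the bounds on $\rho$ and $\vt$ hold.

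\begin{Remark}\label{SCOPE}
Our hypotheses differ from those of \cite{OVY93} in other respects than the kinetic energy, and neither theorem contains the other.
\begin{enumerate}
 \item[(a)] The density is small, and the forces saturate in crowded regions. Unsaturated pair potentials and hard cores are not covered.
 \item[(b)] The collisions have bounded rate per particle. Their range is macroscopically negligible, but grows like an arbitrarily small power of $\e^{-1}$ in microscopic units.
 \item[(c)] The Brownian kicks are not conservative, and (A3) lets them vanish only slowly. They involve no friction, so they do not slow down fast particles. The sum of the kicks received by one particle during $[0,T]$ is of order $\sqrt\nu$.
\end{enumerate}
\end{Remark}

\subsection{Some notation}
Constants $c,C>0$ do not depend on $\e$ or $t$, while constants in $O_\e(\cdot)$ may depend on $\e$. In an error term $\e^{-3+c}$ the exponent depends only on $a$ and $b$. We always take $\e$ small, and put
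\[
 \la v\ra=(1+|v|^2)^{1/2},\qquad K=|\log\e|^{2/3}.
\]
A particle is \emph{fast} if $|v_k|>K$. We often omit $t$. We write $\E$ and $\E_G$ for the expectations under $F$ and $G$, and $H=H(F|G)$. We use the entropy inequality $\E Y\le H+\log\E_Ge^Y$ without comment. The entropy production of the collisions is
\[
 \cD=\frac12\sum_{k<j}\iint c_{kj}(F^\star-F)(\log F^\star-\log F)\,d\bn\,dz .
\]

For a Borel set $A\subset\T_\e\times\R^3$, let $\omega_A$ be the configuration in $A$ and $n_A$ its cardinality. Let $F_A$ and $G_A$ be the densities of $\omega_A$ under $F$ and $G$. A spatial region $A$ is identified with $A\times\R^3$. For a bounded weight $w\ge0$ on $\T_\e\times\R^3$ define
\begin{equation}\label{WEIGHT}
 H(A)=\E\log\frac{F_A}{G_A},\qquad H[w]=\int_0^\infty H(\{w>s\})\,ds .
\end{equation}
This is the Choquet, or Lov\'asz, extension of the set function $H(A)$, see \cite{L83}. Since $H(A)$ increases with $A$ and lies in $[0,H]$,
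\begin{equation}\label{MONO}
 (\inf w)H\le H[w]\le(\sup w)H,\qquad |H[w']-H[w]|\le\|w'-w\|_\infty H .
\end{equation}

\subsection{Main idea of proof}
We estimate the growth of $H[\vt]$.

\textbf{Step 1.} Free flight changes the weight seen by each particle. For particles that are not fast, \eqref{MONO} bounds the effect by $CKH$. For a fast particle, the effect is its cubic energy current plus its speed times the information it carries. Because of the kicks this information is $O(|\log\e|)$.

\textbf{Step 2.} The change of the reference state produces the usual currents. Their cubic part cancels the contribution of the fast particles in Step 1, precisely because the weight is the temperature.

\textbf{Step 3.} Forces and collisions move entropy across the level sets of $\vt$. The flux due to the forces is at most $C\sqrt{IH}$, where $I$ is the Fisher information dissipated by the kicks. This costs $CH/\nu$.

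\textbf{Step 4.} The resulting Gronwall factor is $\exp(C(K+\nu^{-1}))=\e^{-o(1)}$. We therefore need local equilibrium with a polynomial error, which a compactness argument would not give. For the velocities it follows from the spectral gap of Kac's model. For the positions we test the dynamics with observables that are linear in the velocities. This device comes from the ergodic argument of \cite{OVY93}, and we make it quantitative by solving a divergence equation with polynomial bounds.

\subsection{Structure of the work}
Section 4 concerns local Gibbs states, and Section 5 the regularity of $F_t$ and the fast particles. The weighted entropy estimate is proved in Section 6. Section 7 establishes local equilibrium and completes the proofs of Theorems \ref{MAIN} and \ref{LIMIT}. From now on we work under the hypotheses of Theorem \ref{MAIN}.

\section{Some properties of local Gibbs states}

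\subsection{Concentration}
\begin{Lemma}\label{CONC}
\begin{enumerate}
 \item[(a)] If $|\varphi(r,v)|\le g(r)\la v\ra^2$ and $\sup g$ is small enough, then $Y=\sum_k\varphi(z_k)$ satisfies $\log\E_Ge^{Y-\E_GY}\le C\int g^2$.
 \item[(b)] $\E\sum_k|v_k|^2\1_{\{|v_k|>K\}}\le CH+1$.
 \item[(c)] Let $C\le\ell\le R$, $|\eta|\le C\ell^{-3}\1_{\{|x|\le3\ell\}}$ and $|\varphi(v)|\le\la v\ra^2$. Put $Y_y=\sum_k\eta(r_k-y)\varphi(v_k)$ and $\Upsilon(x)=\min(x^2,|x|)$. Then
 \[
  \E\int\Upsilon(Y_y-\E_GY_y)\,dy\le CH+C\e^{-3}\ell^{-3}.
 \]
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Integrating out the velocities replaces $\varphi$ by $\log\int e^\varphi M\,dv=\int\varphi M\,dv+O(g^2)$. Now apply Lemma \ref{GIBBS}(a),(b).

(b) For small $c>0$, Poisson domination bounds $\log\E_G\exp\big(c\sum_k|v_k|^2\1_{\{|v_k|>K\}}\big)$ by $C\e^{-3}e^{-cK^2}$, which tends to zero.

(c) Let $y$ range over a periodic lattice with spacing between $7\ell$ and $8\ell$, and put $x_y=Y_y-\E_GY_y$. The windows are disjoint. Hence (a) gives, for $|\tau_y|\le c_0$,
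\[
 \E_G\exp\Big(\ell^3\sum_y\tau_yx_y\Big)\le\exp\Big(C_1\ell^3\sum_y\tau_y^2\Big).
\]
Integrate each $\tau_y$ over $[-c_0,c_0]$ against $\ell^{3/2}e^{-C_2\ell^3\tau_y^2}d\tau_y$, where $C_2=C_1+1$. On the right each integral is bounded. On the left keep only an interval of length $\ell^{-3/2}$ on which $\tau_y$ has the sign of $x_y$, starting at $|\tau_y|=\min(|x_y|/(4C_2),c_0/2)$. This contributes at least $c\exp(c\ell^3\Upsilon(x_y))$. Therefore $\E\sum_y\ell^3\Upsilon(x_y)\le CH+C\e^{-3}\ell^{-3}$. Average over the translates of the lattice.
\end{proof}

\subsection{The currents}
Define $\Lambda=(\Lambda_0,\Lambda_1,\Lambda_2)$ by $\zeta M=\exp(\Lambda_0+\Lambda_1\cdot v+\Lambda_2|v|^2/2)$, so that $\Lambda_1=u/\vt$ and $\Lambda_2=-1/\vt$. Summing over the spatial indices $i,j$, put
\begin{align*}
 \sigma_k^0&=(\partial_t+v_k\cdot\nabla)\Lambda\cdot(1,v_k,\tfrac12|v_k|^2)+\partial_t\Lambda_2\,U_k
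 +\partial_i\Lambda_1^j\,(\Xi_k^{ij}-\delta_{ij}U_k)+\partial_i\Lambda_2\,\Xi_k^{ij}v_k^j,\\
 \sigma_k&=\sigma_k^0-\nu\frac{\Delta_vM}{M}(z_k)=\sigma_k^0-\nu\,\frac{|v_k-u|^2-3\vt}{\vt^2}.
\end{align*}
Freeze the coefficients at $(t,x)$. Let $\bar\sigma(t,x;\Lambda')$ be the mean of $\sum_k\sigma_k$ per unit volume in the homogeneous equilibrium with parameter $\Lambda'$, and write $\bar\sigma=\bar\sigma(t,x;\Lambda(t,x))$. The term containing $\nu$ does not contribute to $\bar\sigma$.

\begin{Lemma}\label{CURRENT}
\begin{enumerate}
 \item[(a)] $(\partial_t+\e^{-1}\cA)\log G=\sum_k\sigma_k^0-\E_G\sum_k\sigma_k^0+O\big(\e\sum_k\la v_k\ra+\e^{-2}\big)$.
 \item[(b)] $\vt\sigma_k=-(\partial_t\vt+v_k\cdot\nabla\vt)\log M(z_k)+O(\la v_k\ra^2)$.
 \item[(c)] The gradient of $\Lambda'\mapsto\bar\sigma(t,x;\Lambda')$ vanishes at $\Lambda'=\Lambda(t,x)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Up to normalization, $\log G=\sum_k\Lambda\cdot(1,v_k,\frac12|v_k|^2)+\int\Lambda_2\Phi(\psi)$. The terms of $\cA\log G$ that involve the interaction are
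\[
 \sum_k\Lambda_1(\e r_k)\cdot f_k+\sum_k\int\big(\Lambda_2(\e r_k)-\Lambda_2(\e x)\big)\Phi'(\psi)\,v_k\cdot\nabla\chi(x-r_k)\,dx .
\]
Use \eqref{STRESS} and Taylor's formula. The derivative of the normalization is determined by the identity $\E_G(\partial_t+\e^{-1}\cA)\log G=0$.

(b) The cubic part of both sides is $|v_k|^2\,v_k\cdot\nabla\vt/(2\vt)$.

(c) Regard $\fp$ and $u=-\Lambda_1/\Lambda_2$ as functions of $\Lambda$. By Lemma \ref{GIBBS}(d), $\nabla_\Lambda\fp=(\rho,\rho u,e)$. It follows that $\nabla_\Lambda(\fp u_i)$ is the $i$th flux in \eqref{EULER}. Thus \eqref{HEAT} takes Godunov's symmetric form
\begin{equation}\label{GODUNOV}
 \nabla^2_\Lambda\fp\;\partial_t\Lambda+\nabla^2_\Lambda(\fp u_i)\,\partial_i\Lambda=(0,0,3\nu\rho).
\end{equation}
By Lemma \ref{GIBBS}(e),
\[
 \bar\sigma(t,x;\Lambda')=\partial_t\Lambda\cdot\nabla_\Lambda\fp(\Lambda')+\partial_i\Lambda\cdot\nabla_\Lambda(\fp u_i)(\Lambda')
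 -\nu\rho'\,\frac{|u'-u|^2+3\vt'-3\vt}{\vt^2}.
\]
Since $d\vt'=\vt'^2d\Lambda_2'$, the gradient at $\Lambda'=\Lambda$ is the difference of the two sides of \eqref{GODUNOV}.
\end{proof}

\section{The interacting particle system}

\subsection{Regularity of the law}
For fixed $\e$ the forces and the rates are smooth and bounded, and the collisions are orthogonal maps of the velocities. Hence the process is well defined. Weighted energy estimates for the forward equation show that $F_t$ is smooth in all variables and rapidly decreasing in $v$, together with its derivatives. Comparison with a function $c_\e\exp(-C_\e t-C\sum_k|v_k|^2)$ gives a Gaussian lower bound. These qualitative facts justify the differentiations and integrations by parts below, and they show that $H$ and $\cD$ are continuous in $t$.

The mean total energy grows at rate $3\nu N$, and $|U|\le CN$. Therefore
\begin{equation}\label{ENERGY}
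 \E\sum_k\la v_k\ra^2\le C\e^{-3}.
\end{equation}

Let $z_k^A=z_k$ if $z_k\in A$, and let $z_k^A$ be an extra point $\partial$ otherwise. Write $F^A$ for the density of $z^A=(z_1^A,\dots,z_N^A)$ with respect to $(\1_Adz+\delta_\partial)^{\otimes N}$. By symmetry,
\begin{equation}\label{LABEL}
 F_A(\omega_A)=\frac{N!}{(N-n_A)!}\,F^A(z^A).
\end{equation}
The next lemma says that one particle carries $O(|\log\e|)$ units of information.

\begin{Lemma}\label{INFO}
Let $A$ be a Borel set and let $\mathcal G$ be a sub-$\sigma$-field of $\sigma(z_j:j\ne k)$. Let $\xi$ be the logarithm of the conditional density of $z_k^A$ given $\mathcal G$, evaluated at $z_k^A$. Then $\E\, e^{|\xi|/13}\le\e^{-C}$.
\end{Lemma}
\begin{proof}
A bar will denote integration over $z_k$. Consider first $p=F/\bar F$.

Fix $\tau\in(0,1]$. Switch off the collisions and the forces during $[(t-\tau)_+,t]$, and call the resulting density $F'$. A collision occurs in this interval with probability at most $\lambda N\tau$. By Girsanov's theorem, removing the forces costs a relative entropy of at most $CN\tau/(\e^2\nu)$. Pinsker's inequality gives $\|F-F'\|_1\le\e^{-C}\sqrt\tau$.

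The modified particles move independently, with a doubly stochastic Gaussian kernel. If $\tau\le t$, this kernel is bounded by $Q=\e^{-C}\tau^{-6}$, so that $F'\le Q\bar F'$. If $\tau>t$, the same inequality is inherited from $F_0\le C\bar F_0$, which follows from \eqref{PAP}. Consequently
\[
 \mathbb P(p>2Q)\le2\int(F-Q\bar F)_+\le2\|F-F'\|_1+2\int F'\Big(1-\frac{\bar F}{\bar F'}\Big)_+\le\e^{-C}\sqrt\tau .
\]
As $\tau$ is arbitrary, $\mathbb P(p>y)\le\e^{-C}y^{-1/12}$ for all $y>0$. Hence $\E\int p^{14/13}dz_k\le\e^{-C}$. By Jensen's inequality, the same bound holds for the conditional density $p$ of $z_k$ given $\mathcal G$.

Next, $p^{12/13}\le p\la v\ra^2+\la v\ra^{-24}$, so $\E\int p^{12/13}dz_k\le C\e^{-3}$. Finally, $\E\, e^{\pm\xi/13}\le1+\E\int p^{1\pm1/13}dz_k$, where the term $1$ accounts for the point $\partial$.
\end{proof}

\subsection{The entropy of the fast particles}
\begin{Proposition}\label{FAST}
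Let $h>0$, and let $w,w'\ge0$ be bounded weights with $|w'-w|\le h|v|\1_{\{|v|>K\}}$. Then
\[
 \Big|H[w']-H[w]+\E\sum_k(w'-w)(z_k)\log M(z_k)\Big|\le ChK(H+1).
\]
\end{Proposition}
\begin{proof}
Passing through $\min(w,w')$, we may assume $w\le w'$. Put $A=\{w>s\}$, $B=\{w'>s\}$ and $E=B\setminus A$. Write $H(A)=-S(A)-\E\log G_A$, where $S(A)=-\E\log F_A$.

By \eqref{PAP}, inserting a point $z$ multiplies $G$ by a factor between $cM(z)$ and $CM(z)$. This property passes to $G_B$. Since $G_B/G_A$ is a probability density in $\omega_E$,
\begin{equation}\label{F1}
 \log G_B-\log G_A=\sum_{z_k\in E}\big(\log M(z_k)+O(1)\big)+O\Big(\int_EM\Big).
\end{equation}
Compare the conditional law of $\omega_E$ given $\omega_A$ with the Poisson process of intensity $\mu=\e^3\la v\ra^{-5}$. Positivity of relative entropy gives
\begin{equation}\label{F2}
 S(B)-S(A)\le\E\sum_{z_k\in E}|\log\mu(z_k)|+\int_E\mu .
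\end{equation}

For a lower bound, pass from $z^A$ to $z^B$ one coordinate at a time. The $k$th increment of the entropy is the conditional entropy of $z_k^B$ given $z_k^A$ and some information on the other particles. It decreases if we condition on all the other particles. With $p=F/\bar F$ as in the previous proof, it is therefore at least $-\E\int_Ep\log(p/p(A^c))$. Here we dropped the nonnegative contribution of the point $\partial$. Together with \eqref{LABEL} this gives
\begin{equation}\label{F3}
 S(B)-S(A)\ge-N\,\E\Big[\1_E(z_1)\log\frac{Np(z_1)}{p(A^c)}\Big].
\end{equation}
If $z_1\in E$, then $w(z_1)\le s$, so that $p(A^c)\ge V:=p(\{w\le w(z_1)\})$. The variable $V$ does not depend on $s$, and $\mathbb P(V\le x)\le x$. By Lemma \ref{INFO}, the variable $\xi=\log_+(Np(z_1)/V)$ satisfies $\E(\xi-C|\log\e|)_+^2\le\e^{12}$ if $C$ is large.

Now integrate \eqref{F1}--\eqref{F3} over $s$, using $\int\1_E\,ds=w'-w$. Treat the excess $(\xi-C|\log\e|)_+$ by the Cauchy--Schwarz inequality and \eqref{ENERGY}. The quantity to be estimated is then at most
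\[
 Ch+Ch\,\E\sum_k\1_{\{|v_k|>K\}}|v_k|\big(|\log\e|+\log\la v_k\ra\big).
\]
For a fast particle the last bracket is at most $CK|v_k|$. Lemma \ref{CONC}(b) completes the proof.
\end{proof}

\section{The weighted entropy estimate}
In this section $A_s=\{r:\vt(t,\e r)>s\}$, and $s$-integrals run over $(0,\max\vt)$. For $s<\vt_*$ the set $A_s$ is the whole torus. We fix $C_0>2\|\nabla\vt\|_\infty$.

\subsection{The flux due to the forces}
For $r_k\in A$ put $\xi_k^A=\nabla_{v_k}\log(F_A/G_A)$. Let $\xi_k$ be the same quantity for the whole torus, and let $I=\E\sum_k|\xi_k|^2$. Then $\xi_k^A=\E[\xi_k|z^A]$.

\begin{Proposition}\label{FORCE}
We have
\[
 \frac1\e\int\Big|\E\sum_{r_k\in A_s}\big(f_k-\E_G[f_k|\omega_{A_s}]\big)\cdot\xi_k^{A_s}\Big|\,ds\le C\sqrt{IH}.
\]
\end{Proposition}
\begin{proof}
Fix $s$, and put $A=A_s$ and $A'=A_{s-C_0\e}$. The set $A'$ contains the unit neighbourhood of $A$. Since $\xi_k^A$ is a function of $z^A$, we may replace the bracket by
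\[
 \tilde f_k=\int d(x)\nabla\chi(x-r_k)\,dx,\qquad
 d(x)=\E[\Phi'(\psi(x))|\omega_A]-\E_G[\Phi'(\psi(x))|\omega_A].
\]
Let $\psi_A$ be the part of $\psi$ due to the particles in $A$. A nonnegative function $\chi\in C_c^2$ satisfies $|\nabla\chi|^2\le C\chi$. Hence
\[
 \sum_{r_k\in A}|\tilde f_k|^2\le C\int\psi_Ad^2 .
\]

Condition on $\omega_A$ and consider $Y=\int\psi_A\,d\,\Phi'(\psi)\,dx$. This is a function of $\omega_{A'}$, and its conditional means under $F$ and $G$ differ by exactly $\int\psi_Ad^2$. By (A1) we have $|d|\le C/(1+\psi_A)$. For $y\notin A$, (A1) also gives
\[
 |D_yY|\le C\int\chi(x-y)\sqrt{\psi_A(x)}\,|d(x)|\,dx\le C .
\]
Let $\mathcal H$ be the relative entropy of the two conditional laws of $\omega_{A'}$. Lemma \ref{GIBBS}(b), applied in $A^c$, yields for small $\tau>0$
\[
 \tau\int\psi_Ad^2\le\mathcal H+C\tau^2\int\psi_Ad^2 .
\]
Choose $\tau$ so small that $C\tau\le\frac12$. By the chain rule $\E\mathcal H=H(A')-H(A)$, and therefore
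\[
 \int\E\sum_{r_k\in A_s}|\tilde f_k|^2\,ds\le C\int\big(H(A_{s-C_0\e})-H(A_s)\big)\,ds\le C\e H .
\]
Finally, $\tilde f_k=0$ unless $0<\vt(\e r_k)-s\le C_0\e$. This event is determined by $z^{A_s}$. By Jensen's inequality, the $s$-integral of $\E\sum_k|\xi_k^{A_s}|^2$ restricted to it is at most $C_0\e I$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{The flux due to the collisions}
\begin{Proposition}\label{COLLFLUX}
We have
\[
 \iint(\cC F)\log\frac{F_{A_s}}{G_{A_s}}\,dz\,ds\le-\frac{\vt_*}2\cD+\e^{-3+c}.
\]
\end{Proposition}
\begin{proof}
Functions of the positions do not contribute. Up to such a function,
\[
 \int\log G_{A_s}\,ds=\sum_k\vt\log M(z_k)=\sum_k\big(u(\e r_k)\cdot v_k-\tfrac12|v_k|^2\big).
\]
A collision of $k$ and $j$ changes this by at most $C\e R|v_k-v_j|$. By \eqref{ENERGY}, the contribution of $G$ is at most $C\lambda\e R\,\e^{-3}$.

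By \eqref{LABEL}, it remains to estimate $\iint c_{kj}(F^\star-F)\log F^{A_s}\,d\bn\,dz$ for $k<j$. If $s<\vt_*$, the sum of these terms is $-\cD$. For the other levels we split according to the value of $\vt(\e r_k)-s$.

If this value exceeds $C_0\e R$, then $c_{kj}$ is a function of $z^{A_s}$ and vanishes unless $r_j\in A_s$. Integrating out the particles outside $A_s$ gives minus an entropy production of $F^{A_s}$, which is nonpositive. If the value is below $-C_0\e R$, then both particles are outside $A_s$. The collision leaves $\log F^{A_s}$ unchanged and the integral vanishes.

In the remaining layer, write $\log F^{A_s}$ as the sum of a function of the other $N-2$ particles and of $\xi$, the logarithm of the conditional density of $(z_k^{A_s},z_j^{A_s})$. The first summand is invariant under the collision, so it does not contribute. The second is a sum of two variables as in Lemma \ref{INFO}, so $\E\, e^{\alpha|\xi|}\le\e^{-C}$ with $\alpha=1/26$. We may also subtract the constant $\xi_0=C_1|\log\e|$ from $\xi$.

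Young's inequality gives, for every real $y$,
\[
 (F^\star-F)y\le(F^\star-F)(\log F^\star-\log F)+F(e^y-1-y).
\]
With $y=\alpha(\xi-\xi_0)$ we obtain
\[
 (F^\star-F)(\xi-\xi_0)\le C(F^\star-F)(\log F^\star-\log F)+CF\big(\xi_0+e^{\alpha(|\xi|-\xi_0)}\big).
\]
If $C_1$ is large, the exponential contributes at most $1$ in total. For given positions, the layer corresponds to an interval of levels of length $2C_0\e R$. Its total contribution is thus at most $C\e R\,(\cD+\lambda N|\log\e|)+1$. Since $\lambda\e R=\e^{1-a-b}$, the assertion follows.
\end{proof}

\subsection{The balance inequality}
\begin{Proposition}\label{BALANCE}
Let $\mathcal R=\E\sum_k\vt\sigma_k\1_{\{|v_k|\le K\}}-\int_{\T_\e}\vt\bar\sigma\,dx$. Then, for $t\le T$,
\[
 \vt_*H(F_t|G_t)+\frac{\vt_*}2\int_0^t\cD\,dt'\le\int_0^t\Big(C(K+\nu^{-1})H-\mathcal R\Big)dt'+\e^{-3+c}.
\]
\end{Proposition}
\begin{proof}
Let $\tilde F$ and $\tilde G$ be the images of $F_t$ and $G_t$ under the free flight $r_k\mapsto r_k+hv_k/\e$. We estimate the increment of $H[\vt]$ on $[t,t+h]$ along the chain
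\[
 (F_t,G_t,\vt_t)\to(\tilde F,\tilde G,\vt_{t+h})\to(\tilde F,G_{t+h},\vt_{t+h})\to(F_{t+h},G_{t+h},\vt_{t+h}).
\]

\textit{Step 1: free flight.} The weighted entropy of the second triple equals $H[w_h]$, computed for $(F_t,G_t)$ with the weight $w_h(r,v)=\vt(t+h,\e r+hv)$. Let $w$ be equal to $w_h$ for $|v|\le K$ and to $w_0$ otherwise. By \eqref{MONO}, $H[w]-H[w_0]\le ChKH$. Proposition \ref{FAST} applies to $w$ and $w_h$, with $Ch$ in place of $h$. Using Lemma \ref{CURRENT}(b) and Lemma \ref{CONC}(b), we find
\begin{equation}\label{S1}
 H[w_h]-H[w_0]\le h\,\E\sum_k\vt\sigma_k\1_{\{|v_k|>K\}}+ChK(H+1)+O_\e(h^2).
\end{equation}

\textit{Step 2: change of the reference state.} From here on all quantities are taken at time $t+h$, and $A=A_s$. The increment of $H(A)$ is the $\tilde F$-expectation of $\log(\tilde G_A/G_A)$.

Let $G^\tau$ be the image of $G_{t+h-\tau}$ under free flight for time $\tau$, and expand $\log G_A^\tau$ at $\tau=0$. Its second derivative is the conditional mean of $\partial_\tau^2\log G^\tau$ plus the conditional variance of $\partial_\tau\log G^\tau$. By Poisson domination, this is bounded by a polynomial in the velocities of $\omega_A$, uniformly in $A$. Hence the increment is
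\[
 -h\,\E\,\E_G\Big[\Big(\partial_t+\e^{-1}\sum_kv_k\cdot\nabla_{r_k}\Big)\log G\,\Big|\,\omega_A\Big]+O_\e(h^2).
\]
The expression inside equals $(\partial_t+\e^{-1}\cA)\log G-\e^{-1}\sum_kf_k\cdot\nabla_v\log M(z_k)$. We treat the two parts separately.

In the second part, the particles outside $A$ have conditional mean zero. For $r_k\in A$, the vector $\E_G[f_k|\omega_A]$ depends only on the positions in $A$. So its scalar product with $\nabla_{v_k}\log F_A$ has mean zero, and we may replace $\nabla_v\log M(z_k)$ by $-\xi_k^A$.

For the first part use Lemma \ref{CURRENT}(a) and Lemma \ref{GIBBS}(c). Its conditional mean is $\sum_{r_k\in A}\sigma_k^0-\int_A\bar\sigma$, up to an error bounded by a constant times
\[
 \e^{-2}+\sum_k\la v_k\ra\big(\e+\1_{\{0<\vt(\e r_k)-s\le C_0\e\}}\big)+\int_{A^c}2^{-\mathrm{dist}(x,A)}dx .
\]
Since $\mathrm{dist}(x,A_s)\ge(s-\vt(\e x))/(C_0\e)$, the $s$-integral of this error has mean $O(\e^{-2})$. The increment of $H[\vt]$ in this step is therefore
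\begin{equation}\label{S2}
 h\Big(-\E\sum_k\vt\sigma_k^0+\int\vt\bar\sigma-\frac1\e\int\E\sum_{r_k\in A_s}\E_G[f_k|\omega_{A_s}]\cdot\xi_k^{A_s}\,ds+O(\e^{-2})\Big)+O_\e(h^2).
\end{equation}

\textit{Step 3: forces, collisions and kicks.} By convexity, the increment of $H(A)$ is at most $\int(F-\tilde F)\log(F_A/G_A)$. The forward equation gives
\[
 F-\tilde F=h\Big(-\e^{-1}\sum_kf_k\cdot\nabla_{v_k}F+\cC F+\nu\sum_k\Delta_{v_k}F\Big)+O_\e(h^2),
\]
with a rapidly decreasing remainder. The function $\log(F_A/G_A)$ differs from $(N-n_A)\log|A^c|$ by a function of quadratic growth in $v$, where $|A^c|$ is the spatial volume. So the remainder contributes $O_\e(h^2)$, uniformly in $s$. Integration by parts shows that the forces and the kicks contribute $h$ times
\[
 \E\sum_{r_k\in A}\Big(\e^{-1}f_k\cdot\xi_k^A-\nu|\xi_k^A|^2+\nu\frac{\Delta_vM}M(z_k)\Big).
\]
Integrate over $s$, add \eqref{S2}, and apply Propositions \ref{FORCE} and \ref{COLLFLUX}. Steps 2 and 3 together increase $H[\vt]$ by at most
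\[
 h\Big(-\E\sum_k\vt\sigma_k+\int\vt\bar\sigma+C\sqrt{IH}-\vt_*\nu I-\frac{\vt_*}2\cD+\e^{-3+c}\Big)+O_\e(h^2).
\]
Here $C\sqrt{IH}-\vt_*\nu I\le CH/\nu$. On adding \eqref{S1}, the currents of the fast particles cancel. Sum over a partition of $[0,t]$ and let $h\to0$ at fixed $\e$. It remains to use \eqref{MONO} and $H(F_0|G_0)\le4|\log\e|$.
\end{proof}

\section{Local equilibrium}
Let $\ell=\e^{-c_1}$, where $c_1=c_1(a,b)>0$ is small. The exponents in the bounds $\ell^C$ below are absolute. We choose $c_1$ so that all these powers are at most $\min(R^{1/4},(\e\lambda)^{-1/2})$. Note that $K\le\ell$.

Let $B=B_y$ be the cube of side $\ell$ centred at $y$, and let $B^+$ be its $2$-neighbourhood. Let $n_\partial$ be the number of particles within distance $2$ of $\partial B$. Put
\[
 \rho^B=\ell^{-3}n_B,\qquad W^B=\ell^{-3}\sum_{r_k\in B}W_k .
\]

\subsection{A divergence equation for the positions}
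The constant $\rho_1$ is decreased once in the next proof, depending only on $\chi,\Phi,\vt_*$. We set $\rho_*=\rho_1/4$. Fix $\kappa_0\in C_c^\infty((0,2\rho_*))$ equal to one on a fixed neighbourhood of the range of $\rho$.

\begin{Lemma}\label{FIELD}
Let $\theta$ range over a compact subset of $(\vt_*/2,\infty)$. There are smooth vector fields $X_k(r,\theta)$ which vanish for $r_k\notin B^+$, depend only on the particles in $B^+$, and satisfy
\begin{equation}\label{DIV}
 \sum_k\big(\theta\Div_{r_k}X_k+f_k\cdot X_k\big)=\kappa_0(\rho^B)\big(W^B-\la W\ra(\rho^B,\theta)\big)+O\big(\ell^{-1}+\ell^{-3}n_\partial+\ell^{-4}n_{B^+}\big).
\end{equation}
Moreover $\sum_k|\partial X_k|\le\ell^C$ for every partial derivative $\partial$ in $(r,\theta)$ of order at most two.
\end{Lemma}
\begin{proof}
Fix the particles outside $B$ and the number $n\le\rho_1\ell^3$ of particles inside. Let $\mu_n$ be the canonical Gibbs measure of the latter at temperature $\theta$. Let $E_k$ be the conditional expectation that integrates out $r_k$.

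By \eqref{PAP}, the conditional density of $r_k$ lies between $c\ell^{-3}$ and $C\ell^{-3}$. Moving or inserting one other particle changes it by at most $C\ell^{-3}$ in total variation. Take $\rho_1$ so small that $C\rho_1\le\frac12$. This is Dobrushin's condition \cite{D70}: under the maximal coupling, the dynamics with generator $\sum_k(E_k-1)$ contracts the expected number of disagreeing coordinates at rate $\frac12$.

\textit{Step 1: equivalence of ensembles.} Condition $\mu_{n+1}$ on its last particle. The one-particle kernels then differ from those of $\mu_n$ by $C\ell^{-3}$. So the two measures can be coupled with an expected number $O(1)$ of disagreements. Moving or inserting one other particle changes $E_1W_1$ by at most $C\ell^{-3}$. It follows that $|\mu_{n+1}(W^B)-\mu_n(W^B)|\le C\ell^{-3}$.

For $n\le\rho_1\ell^3/2$ we deduce that $|\mu_{n'}(W^B)-\mu_n(W^B)|\le C\ell^{-3}|n'-n|$ for all $n'$, the case $n'>\rho_1\ell^3$ being trivial. Average $n'$ over the Gibbs measure in $B$ with activity $\zeta(n\ell^{-3},\theta)$. By Lemma \ref{GIBBS}(b),(c), $n'$ has mean $n+O(\ell^2)$ and variance $O(\ell^3)$. Another use of Lemma \ref{GIBBS}(c) gives
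\begin{equation}\label{ENS}
 \mu_n(W^B)=\la W\ra(n\ell^{-3},\theta)+O(\ell^{-1}).
\end{equation}

\textit{Step 2: an exact solution.} Let $Q_\tau$ be the semigroup generated by $\sum_k(E_k-1)$, and put $g=\int_0^\infty(Q_\tau W^B-\mu_n(W^B))\,d\tau$. By the contraction property,
\[
 W^B-\mu_n(W^B)=\sum_{r_k\in B}(g-E_kg),\qquad|g-E_kg|\le C .
\]
Fix all particles except the $k$th, and let $V(r_k)$ be the energy needed to insert it. This function is bounded, and $\nabla V=-f_k$. The function $\1_Be^{-V/\theta}(g-E_kg)$ of $r_k$ has integral zero. Integrating it successively in the three coordinates, each time after subtracting the mean in that coordinate, we write it as the distributional divergence of a field $j_k$. This field is supported in $\bar B$ and bounded by $C\ell$.

Set $X_k^0=\kappa_0(\rho^B)\theta^{-1}e^{V/\theta}j_k$. Then $\sum_k|X_k^0|\le C\ell^4$ and, in the sense of distributions,
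\[
 \sum_k\big(\theta\Div_{r_k}X_k^0+f_k\cdot X_k^0\big)=\kappa_0(\rho^B)\big(W^B-\mu_{n_B}(W^B)\big).
\]
In particular $|\sum_k\Div_{r_k}X_k^0|\le C\ell^4$.

\textit{Step 3: smoothing.} Let $X$ be the mollification of $X^0$ in $\theta$ and in each position at scale $\ell^{-8}$. The derivative bounds are immediate. Under displacements of this size, $f_k$ and $W_k$ change by at most $C\ell^{-8}n_{B^+}$ for the particles concerned, and $n_B$ changes by at most $n_\partial$. Together with \eqref{ENS} this proves \eqref{DIV}.
\end{proof}

\subsection{Averaging of the velocities}
Let $v\mapsto\hat v$ be a smooth map with bounded first and second derivatives, such that $\hat v=v$ for $|v|\le K$ and $K\le|\hat v|\le\min(|v|,2K)$ otherwise. It is used only in test functions.

Let $\eta$ and $\eta'$ be fixed smooth probability densities rescaled to length $R$. We take $\eta$ supported in $\{|x|\le R/4\}$, and $\eta'$ supported in $\{|x|\le3R\}$ and positive on $\{|x|\le2R\}$. With $\eta_k=\eta(r_k-y)$, put
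\[
 m_y=\sum_k\eta_k\,(1,\hat v_k,|\hat v_k|^2),\qquad\rho_y'=\sum_k\eta'(r_k-y),\qquad\bar m=\rho\,(1,u,|u|^2+3\vt).
\]
For $m=(m^0,m^1,m^2)$ with $m^0>0$, define $u(m)$ and $\theta(m)$ by $m=m^0(1,u(m),|u(m)|^2+3\theta(m))$. Fix a smooth cutoff $\kappa(m,\rho')$ with compact support in $\{m^0>0,\ \theta(m)>\vt_*/2\}$. We take it equal to one on a fixed neighbourhood of all values of $(\bar m,\rho)$.

Let $S_y$ be the set of particles within distance $R/4$ of $y$. The event $(m_y,\rho_y')\in\mathrm{supp}\,\kappa$ is contained in an event $\mathcal P_y=\{m_y^0\ge c,\ \rho_y'\le C\}$, which depends only on the positions. On $\mathcal P_y$ we have $cR^3\le|S_y|\le CR^3$, and $c_{kj}\ge c\lambda R^{-3}$ for $k,j\in S_y$. Let $\Pi_y$ be the operator that averages the velocities of $S_y$ uniformly over the sphere on which their total momentum and kinetic energy are fixed.

\begin{Lemma}\label{AVER}
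If $|Y_y|\le\ell^C\1_{\mathcal P_y}\sum_{k\in S_y}\la v_k\ra$, then $\int|\E(Y_y-\Pi_yY_y)|\,dy\le\e^c(\cD+\e^{-3})$.
\end{Lemma}
\begin{proof}
We use the spectral gap of Kac's model in dimension three \cite{CCL03,CGL08}, in the following form. Consider $n\ge2$ velocities, uniformly distributed with given total momentum and energy. Let $\Pi_{kj}$ average over the direction of $v_k-v_j$. Then
\[
 \mathrm{Var}(g)\le\frac Cn\sum_{k<j}\|g-\Pi_{kj}g\|_2^2,
\]
with $C$ independent of $n$.

For uniform $\bn$, the direction of $v_k^\star-v_j^\star$ has a density bounded below. Also $(x-x')(\log x-\log x')\ge4(\sqrt x-\sqrt{x'})^2$. Applying the gap inequality to $g=\sqrt F$, we obtain
\[
 \int\big\|\1_{\mathcal P_y}(\sqrt F-\Pi_y\sqrt F)\big\|_2^2\,dy\le CR^3\lambda^{-1}\cD .
\]
The function $Y_y^2$ is bounded by $\ell^CR^3\sum_{k\in S_y}\la v_k\ra^2$. This bound is $\Pi_y$-invariant, and its $y$-integral has mean at most $\ell^CR^6\e^{-3}$. Now
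\[
 \E(Y_y-\Pi_yY_y)=\int\big(F-(\Pi_y\sqrt F)^2\big)(Y_y-\Pi_yY_y)\,dz .
\]
The Cauchy--Schwarz inequality bounds the $y$-integral of its modulus by $\ell^C(R^9\lambda^{-1}\e^{-3}\cD)^{1/2}$. Recall that $\lambda\ge R^{10}$.
\end{proof}

\subsection{Replacement of the currents}
Let $\varphi$ be a polynomial of degree at most three. Let $\bar\varphi(m)$ be its mean under the Maxwellian with parameters $u(m),\theta(m)$, and put $\bar w(m)=\bar\varphi(m)\la W\ra(m^0,\theta(m))$.

\begin{Proposition}\label{REPL}
Let $J$ be bounded in $C^1([0,T]\times\T^3)$. Then, for $t\le T$,
\begin{multline*}
 \Big|\int_0^t\E\Big[\sum_kJ\varphi(v_k)W_k\1_{\{|v_k|\le K\}}-\int J\big(\bar w(\bar m)+\nabla\bar w(\bar m)\cdot(m_y-\bar m)\big)dy\Big]dt'\Big|\\
 \le\int_0^t(CKH+\e^c\cD)\,dt'+\e^{-3+c}.
\end{multline*}
\end{Proposition}
\begin{proof}
Write $u_y=u(m_y)$, $\theta_y=\theta(m_y)$ and $\kappa_y=\kappa(m_y,\rho_y')$. Put
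\[
 T_y=\kappa_y\,\kappa_0(\rho^B)\Big(\ell^{-3}\sum_{r_k\in B}\varphi(\hat v_k)W_k-\bar\varphi(m_y)\la W\ra(\rho^B,\theta_y)\Big).
\]
We first prove that
\begin{equation}\label{ONEBLOCK}
 \Big|\int_0^t\!\!\int J\,\E T_y\,dy\,dt'\Big|\le\e^c\int_0^t\cD\,dt'+\e^{-3+c}.
\end{equation}

\textit{Step 1: a test function.} With $X$ from Lemma \ref{FIELD}, set
\[
 \Psi_y=\kappa_y\,\bar\varphi(m_y)\sum_k(\hat v_k-u_y)\cdot X_k(r,\theta_y).
\]
Then $|\Psi_y|\le\ell^C$. One velocity changes $m_y$ by at most $CK^2R^{-3}$, and at most $CR^3$ velocities are involved on $\mathcal P_y$. Hence $|\cC\Psi_y|+\sum_k|\Delta_{v_k}\Psi_y|\le\lambda\ell^C$. Dynkin's formula for $\int J\Psi_y\,dy$, multiplied by $\e$, gives
\begin{equation}\label{DYN}
 \Big|\int_0^t\!\!\int J\,\E\cA\Psi_y\,dy\,dt'\Big|\le\e\lambda\ell^C\e^{-3}\le\e^{-3+c}.
\end{equation}
If $m_y$ and $\rho_y'$ are held fixed, $\cA\Psi_y$ reduces to
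\[
 Y_y=\kappa_y\,\bar\varphi(m_y)\sum_k\Big((f_k\cdot\nabla_{v_k})\hat v_k\cdot X_k+\sum_j(\hat v_k-u_y)\cdot(v_j\cdot\nabla_{r_j})X_k\Big).
\]
The derivatives of $m_y$ and $\rho_y'$ in the positions contribute at most $\ell^CR^{-4}\sum_{|r_k-y|\le3R}|v_k|$. The $y$-integral of this has mean at most $\ell^C\e^{-3}/R$. The derivatives of $m_y$ in the velocities contribute at most
\[
 Y_y'=\ell^C\,\1_{\mathrm{supp}\,\kappa}(m_y,\rho_y')\,\Big|\sum_k\eta_k\,(f_k\cdot\nabla_{v_k})(\hat v_k,|\hat v_k|^2)\Big| .
\]
Lemma \ref{AVER} applies to $T_y$, $Y_y$ and $Y_y'$. By \eqref{DYN}, the bound \eqref{ONEBLOCK} will follow from
\begin{equation}\label{GOAL}
 \int\E\big(\Pi_yY_y'+|\Pi_y(Y_y-T_y)|\big)\,dy\le\e^{-3+c}.
\end{equation}

\textit{Step 2: the averages.} We work on $\mathcal P_y$ and put $n=|S_y|$. Under $\Pi_y$ we have $v_k=u_S+\sqrt{\theta_S}\,g_k$ for $k\in S_y$. Here $u_S$ and $\theta_S$ are fixed, and $g$ is uniform on $\{\sum g_k=0,\ \sum|g_k|^2=3n\}$. The moments of $g_k$ up to order three are those of a standard Gaussian. For $k\ne j$, the mean of $g_k\otimes g_j$ is $-(n-1)^{-1}$ times the identity.

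Represent $g$ as a centred and normalized standard Gaussian vector. Since $\eta_k\le CR^{-3}$, Gaussian tail bounds show that
\[
 \max_k|g_k|\le|\log\e|^{3/5},\qquad
 \Big|\sum_k\eta_kg_k\Big|+\Big|\sum_k\eta_k(|g_k|^2-3)\Big|+\Big|\sum_k\eta_kf_k\cdot g_k\Big|\le R^{-1},
\]
except on an event whose probability is smaller than any power of $\e$. By \eqref{ENERGY}, the exceptional event is negligible in \eqref{GOAL}. We now assume these bounds.

Put $V=|u_S|+\sqrt{\theta_S}$. Then $\sum_k\eta_k|v_k|^2\ge cV^2$ and $|v_k|\le V|\log\e|^{3/5}$. Since $|\hat v|\ge\min(|v|,K)$,
\[
 \sum_k\eta_k|\hat v_k|^2\ge c\min\big(V^2,K^2|\log\e|^{-6/5}\big).
\]
The second entry of the minimum tends to infinity. So there is a constant $C_1$ such that $T_y=Y_y=Y_y'=0$ when $V>C_1$.

Suppose that $V\le C_1$. Then $\hat v_k=v_k$ on $S_y$, and $m_y=m^*+O(R^{-1})$ with $m^*=m_y^0(1,u_S,|u_S|^2+3\theta_S)$. By \eqref{STRESS} we have $\sum_k\eta_kf_k=O(R^{-1})$, whence $Y_y'\le\ell^C/R$. Replace $m_y$ by $m^*$ in $Y_y$ and $T_y$, and use the moments of $g$. Up to errors $\ell^C(1+n_{B^+})/R$, we get
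\begin{align*}
 \Pi_yY_y&=\kappa(m^*,\rho_y')\bar\varphi(m^*)\sum_k\big(\theta_S\Div_{r_k}X_k+f_k\cdot X_k\big)(r,\theta_S),\\
 \Pi_yT_y&=\kappa(m^*,\rho_y')\bar\varphi(m^*)\,\kappa_0(\rho^B)\big(W^B-\la W\ra(\rho^B,\theta_S)\big).
\end{align*}
Now \eqref{GOAL} follows from \eqref{DIV}, because $\int n_\partial\,dy\le C\ell^2N$ and $\int n_{B^+}dy\le C\ell^3N$. This proves \eqref{ONEBLOCK}.

\textit{Step 3: removal of the cutoffs.} Let $E^B=\ell^{-3}\sum_{r_k\in B}\la v_k\ra^2$ and
\[
 d_y=|m_y-\bar m|+|\rho_y'-\rho|+|\rho^B-\rho|+|E^B-\E_GE^B| .
\]
By Lemma \ref{CONC}(c) and Lemma \ref{GIBBS}(c), $\E\int\Upsilon(d_y)\,dy\le CH+\e^{-3+c}$. We make four replacements.
\begin{itemize}
 \item We replace $\varphi(v_k)\1_{\{|v_k|\le K\}}$ by $\varphi(\hat v_k)$. By Lemma \ref{CONC}(b) this costs $CK(H+1)$.
 \item We replace the sum over $k$ by the $y$-integral of $J$ times the block average. This costs $CK^3\e\ell N$.
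 \item We insert the factor $\kappa_y\kappa_0(\rho^B)$. It differs from one only if $d_y\ge c$. In that case the block average is at most $CKE^B\le CK\Upsilon(d_y)$.
 \item We use \eqref{ONEBLOCK}, which leaves $\kappa_y\kappa_0(\rho^B)\bar\varphi(m_y)\la W\ra(\rho^B,\theta_y)$. This is a smooth compactly supported function of $(m_y,\rho_y',\rho^B)$. We replace it by its first-order Taylor polynomial at $(\bar m,\rho,\rho)$, with error $C\Upsilon(d_y)$.
\end{itemize}
In the linear term we may finally replace $\rho^B$ by $m_y^0$. Its coefficient is $C\e$-Lipschitz in $y$, so the error is $O(\e RN)$. This gives the assertion.
\end{proof}

\subsection{From the entropy estimate to the Euler equations}
\begin{proof}[Proof of Theorem \ref{MAIN}]
The function $\vt\sigma_k$ is a finite sum of terms $J\varphi(v_k)W_k$ as in Proposition \ref{REPL}. The corresponding functions $J\bar w(m)$ add up to $\vt\bar\sigma(t,x;\cdot)$, written in the coordinates $m$. By Lemma \ref{CURRENT}(c), the linear terms add up to zero. Hence
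\[
 \Big|\int_0^t\mathcal R\,dt'\Big|\le\int_0^t(CKH+\e^c\cD)\,dt'+\e^{-3+c}.
\]
Insert this in Proposition \ref{BALANCE} and absorb $\e^c\cD$ on the left. Gronwall's lemma yields
\[
 \e^3H(F_t|G_t)\le C\e^c\exp\big(CT(K+\nu^{-1})\big).
\]
By (A3), $K+\nu^{-1}=o(|\log\e|)$. The theorem follows with $\delta=c/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LIMIT}]
The matrix $\nabla_\Lambda^2\fp$ is the limiting covariance, per unit volume, of particle number, momentum and energy. It is positive definite. Indeed, a combination that involves momentum or energy has positive variance given the positions, and the particle number is covered by Lemma \ref{GIBBS}(d). So \eqref{GODUNOV} is symmetric hyperbolic.

For such systems, a smooth solution on $[0,T]\times\T^3$ persists under a small smooth source term, and depends on it in a Lipschitz way in every Sobolev norm, see \cite{K75}. Thus, for small $\nu$, the system \eqref{HEAT} has a solution with the same initial data and at distance $O(\nu)$ in $C^2$ from the given one. Theorem \ref{MAIN} applies to it.

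Let $Y$ be $\sum_kJ\varphi(v_k)$ with $\varphi\in\{1,v^i,|v|^2/2\}$, or $\int J\Phi(\psi)\,dx$. The last quantity equals $\sum_kJU_k+O(\e^{-2})$. By Lemma \ref{CONC}(a) and Lemma \ref{GIBBS}(b), for small $\tau>0$,
\[
 \E|Y-\E_GY|\le\tau^{-1}(H+\log2)+C\tau\e^{-3}.
\]
Take $\tau=\e^{\delta/2}$ and compute $\E_GY$ by Lemma \ref{GIBBS}(c). Since every positive power of $\e$ is $o(\nu)$, the proof is complete.
\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{GIBBS}]
We use the usual coupling of birth and death processes, see e.g.\ \cite{SS14}. Particles die at rate one and are born at rate $\gamma(x,\omega)$. The Gibbs measure is reversible for this process. Let $\gamma_*$ be the upper bound for $\gamma$ given by \eqref{PAP}. Choose $\zeta_*$ so that $k=\gamma_*\1_{\{|x|\le1\}}$ has integral at most $\frac12$. Comparison with births at rate $\gamma_*$ proves (a).

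Run two such processes with common deaths and maximally coupled births. Suppose that their birth rates differ by at most $g(x)$ on equal configurations. Then the intensity $d_t$ of the points at which they disagree satisfies
\[
 \partial_td_t\le-d_t+k*d_t+g. \tag{A}
\]

(b) Let $P_t$ be the semigroup. Apply (A) with equal rates and one initial disagreement. For $|D_xY|\le g(x)\le1$ we get $|D_xP_tY|\le g_t(x)\le1$, where $\|g_t\|_2\le e^{-t/2}\|g\|_2$. By reversibility,
\[
 -\frac d{dt}\E\, e^{P_tY}=\E\int\gamma\,D_xe^{P_tY}\,D_xP_tY\,dx\le C\|g_t\|_2^2\;\E\, e^{P_tY}.
\]
Integrate over $t\in(0,\infty)$.

(c) By (A), two Gibbs measures can be coupled with disagreement intensity at most $\sum_{j\ge0}k^{*j}*g$. The kernel $\sum_jk^{*j}$ has mass at most $C2^{-d}$ outside the ball of radius $d$. The intensity in (c) is the mean of $\gamma(x,\omega)$ times the value of $W$ for a particle inserted at $x$. This is a bounded function of the configuration in the unit ball around $x$.

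Condition on the outside of the ball of radius $d=\mathrm{dist}(x,O^c)$ around $x$, with $d$ capped at $1/(4\e)$ on the torus. Compare with the measure that has the constant parameters $\zeta(x),\vt(x)$ and any other outside configuration. We may take $g(y)=C\delta(1+|y-x|)+C\1_{\{|y-x|>d-1\}}$. This proves that the infinite-volume limit $\la W\ra$ exists, and it gives the stated error.

The same comparison shows that covariances of local functions decay exponentially. By (a) and truncation, this extends to functions bounded by powers of local particle numbers. Hence joint cumulants of any fixed order decay exponentially in the diameter of the union of the supports. Derivatives in $\log\zeta$ and $1/\vt$ are sums of such cumulants, so they are bounded uniformly in the volume. Therefore $\la W\ra$ is smooth, and the derivatives converge.

(d) Differentiate the logarithm of the partition function, which tends to zero as $\zeta\to0$, and use (c) and \eqref{PAP}. The quantity $\zeta\partial_\zeta\la1\ra$ is the limiting variance of the particle number per unit volume. Condition on the outside of a periodic family of unit cubes at mutual distance two. The numbers of particles in these cubes become independent, each with variance at least $c\zeta$. So the limit is positive.

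(e) Take $\vt$ constant, a smooth activity $\zeta(\e x)$ and a smooth vector field $X(\e x)$ on $\T_\e$. Integration by parts in the positions gives
\[
 \E\sum_k\big(\e\Div X+\e X\cdot\nabla\log\zeta+\vt^{-1}f_k\cdot X\big)=0 .
\]
Multiply by $\e^2$, use \eqref{STRESS} and (c), and let $\e\to0$. Since $\la1\ra\nabla\log\zeta=\nabla\fp$, the matrix field
\[
 \la\Xi^{ij}\ra-\big(\la U\ra+\vt\fp-\vt\la1\ra\big)\delta_{ij}
\]
has zero divergence in the index $i$ for every profile $\zeta$. Hence it does not depend on $\zeta$. It tends to zero as $\zeta\to0$.
\end{proof}

\end{document}
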